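# Entropy determines minimax redundancy and Kullback–Leibler risk for arbitrary classes of densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Covering numbers bound the cost of predicting independent observations under logarithmic loss. Matching lower bounds usually require Kullback–Leibler divergence to be comparable with squared Hellinger distance, and the standard upper bound on estimation risk can be too large by a logarithmic factor. We remove both limitations. First, the covering bound of Yang and Barron equals the minimax redundancy up to a universal constant, for every class of densities and every sample size. Second, for every class of finite Kullback–Leibler radius, local covering numbers determine $\max_{k\le n}kR_{k-1}$ up to universal constants, where $R_k$ is the minimax risk from $k$ observations. In particular, the risk is $O(1/n)$ exactly when the local entropy is bounded. Neither convexity nor bounded density ratios are assumed. The main step converts a fractional Kullback–Leibler cover into an ordinary cover at a cost independent of the size of the class. Two examples show that the running maximum cannot be dispensed with.

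**Keywords.** Density estimation; local entropy; progressive mixtures; universal coding.

## 1. Introduction

Kullback–Leibler divergence measures the expected excess length of a code and the expected excess logarithmic loss of a forecast. A basic question in both settings is how the size of a model governs the best attainable performance.

Let $\mathcal P$ be a nonempty class of probability densities with respect to a $\sigma$-finite measure $\mu$ on a standard Borel space $\mathcal X$. Write $D(p\|g)=\int p\log(p/g)\,d\mu$, and let $p^n$ be the joint density of $n$ independent observations from $p$. The minimax risk and the minimax redundancy are
$$
R_k=\inf_{\hat p}\sup_{p\in\mathcal P}\mathbb E_p D(p\|\hat p),
\qquad
C_n=\inf_Q\sup_{p\in\mathcal P}D(p^n\|Q).
$$
Here $\hat p$ is any density estimator based on $k\ge0$ observations, and $Q$ is any density on $\mathcal X^n$. Estimators need not take values in $\mathcal P$. We call $R_0$ the radius of the class.

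Yang and Barron (1999) proved that
$$
nR_{n-1}\le C_n\le Y_n:=\inf_{r>0}\{nr+\log N(\mathcal P,r)\},\tag{1}
$$
where $N(\mathcal P,r)$ is the Kullback–Leibler covering number. Two questions follow. Is the second inequality always of the right order? And what should replace the first, which loses a factor $\log n$ already in regular parametric models?

Earlier answers rely on further structure. The lower bounds of Yang and Barron (1999) match (1) under a comparison between divergence and a squared metric. Haussler and Opper (1997) bound redundancy below by Hellinger entropy, which can be far too small when density ratios are unbounded. The local entropy method of Le Cam (1973) and Birgé (1983) removes the logarithm for Hellinger loss, using the triangle inequality. Jia, Polyanskiy and Wu (2023) carry that method to Kullback–Leibler loss for Gaussian mixtures by proving that the two losses are comparable there.

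The closest work is Compton, Lugosi, Mourtada, Qian and Zhivotovskiy (2026). They point out that the usual reductions do not give sharp risk bounds even from sharp covering numbers. They remove the logarithm for convex classes amenable to ratio covers, including mixtures from an arbitrary finite dictionary.

We answer both questions for general classes. Theorem A2 shows that
$$
C_n\le Y_n\le1350\,C_n\tag{2}
$$
for every $\mathcal P$ and every $n\ge1$. Theorem A3 shows that, whenever $R_0<\infty$,
$$
\max_{1\le k\le n}kR_{k-1}\;\asymp\;\sup_{r>0}\min\{nr,H(r)\}.\tag{3}
$$
Here $H$ is the local Kullback–Leibler entropy defined in (5), and the constants are universal. The condition $R_0<\infty$ says only that the left side is finite. We have not tried to optimise constants.

Section 2 collects definitions. Section 3 builds covers from estimators and obtains (2). Section 4 builds estimators from local covers and obtains (3). Section 5 gives examples, and Section 6 discusses limitations. Formal statements and complete proofs are in the Appendix.

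## 2. Prediction and entropy

### 2.1. Averaged predictive densities

A density $Q$ on $\mathcal X^m$ has predictive densities $Q_i(\cdot\mid x_1,\ldots,x_{i-1})$. Their average
$$
\bar Q=\frac1m\sum_{i=1}^mQ_i(\cdot\mid X_1,\ldots,X_{i-1})\tag{4}
$$
is an estimator based on $m-1$ observations, with risk at most $D(p^m\|Q)/m$ (Lemma A1). When $Q$ is a Bayesian mixture, (4) is the progressive mixture rule (Barron, 1987; Yang and Barron, 1999; Catoni, 2004).

### 2.2. Global and local covering numbers

For a class $\mathcal B$, let $N(\mathcal B,r)$ be the least $L\ge1$ for which there are densities $g_1,\ldots,g_L$ such that
$$
\min_iD(p\|g_i)\le r\quad\text{for every }p\in\mathcal B.
$$
Set $N(\mathcal B,r)=\infty$ if there is no such $L$. Define
$$
B(q,r)=\{p\in\mathcal P:D(p\|q)\le r\},
\qquad
H(r)=\sup_q\log N\big(B(q,r),r/16\big).\tag{5}
$$
All centres are arbitrary densities. Thus $H$ involves only divergences between laws of a single observation.

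We also use the Hellinger distance $h(p,g)=\|\sqrt p-\sqrt g\|_{L^2(\mu)}$, which satisfies $h^2(p,g)\le D(p\|g)$.

## 3. Covers from estimators

### 3.1. Rounding a fractional cover

Let $(g_\omega)$ be a jointly measurable family of densities indexed by a probability space $(\Omega,\nu)$. It is an $(r,a)$-*fractional cover* of $\mathcal B$ if
$$
\nu(G_p)\ge e^{-a}\quad\text{for every }p\in\mathcal B,
\qquad
G_p=\{\omega:D(p\|g_\omega)\le r\}.\tag{6}
$$
An accurate estimator produces such a cover when it is run on artificial data from a suitable reference law. This observation underlies generalised Fano inequalities (Chen, Guntuboyina and Zhang, 2016) and the fractional covering bounds of Chen et al. (2024).

For a metric, the triangle inequality turns (6) into an ordinary cover. For a general set system, rounding costs a factor logarithmic in the number of points to be covered (Lovász, 1975), which gives nothing for an infinite class. Nevertheless, Theorem A1 shows that (6) always implies
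$$
\log N(\mathcal B,50r)\le4a+14.\tag{7}
$$

The proof first divides $\mathcal B$ into at most $e^a$ Hellinger balls. Within each ball, we mix the candidates $g_\omega$ with their average $q$ and truncate them at $e^{a+7}q$. The divergence from $p$ to a modified candidate is then $D(p\|q)$ minus a bounded linear functional of $p$. An entropy bound for Rademacher averages (Meir and Zhang, 2003) and a margin argument (Koltchinskii and Panchenko, 2002) show that one finite sample of candidates serves every $p$ at once.

### 3.2. Minimax redundancy

Suppose that $Q$ has worst-case redundancy $c$ over $n$ observations. Then $\bar Q$ has risk at most $c/n$. Running it on data drawn from $Q$ gives a fractional cover with radius $4c/n$ and exponent of order $1+c$. Inequality (7) now bounds $Y_n$ by a constant times $1+c$. When $c$ is small, the same construction puts the whole class in one ball, which removes the additive constant and gives (2).

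## 4. Localised predictive mixtures

### 4.1. Candidates and weights

Let $q$ be a preliminary estimate and let $\rho$ be a target accuracy. For $j=0,1,\ldots$, cover $B(q,2^j\rho)$ at radius $2^j\rho/16$, and spread prior mass $2^{-j-1}$ evenly over the centres. Apply (4) to this mixture using fresh observations.

If $\rho$ is large enough relative to the local entropy, the new estimate satisfies
$$
\mathbb E_pD(p\|\hat p)\le\tfrac38D(p\|q)+\tfrac14\rho
\quad\text{for every }p\in\mathcal P\tag{8}
$$
(Lemma A6). The bound is linear in the error of $q$. It can therefore be averaged over the preliminary data without any tail estimate.

We repeat this step on blocks of doubling length. Similar restarts remove logarithms in stochastic optimisation (Hazan and Kale, 2014), and localised priors appear in Catoni (2007).

### 4.2. Minimax risk

Write
$$
W_n=\max_{1\le k\le n}kR_{k-1},
\qquad
\Delta_n=\sup_{r>0}\min\{nr,H(r)\}.
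$$
Iteration of (8) bounds $W_n$ above. Applying the construction of Section 3 inside each ball $B(q,r)$ bounds it below. For $R_0<\infty$, the result is
$$
\frac{\Delta_n}{3\times10^6}\le W_n\le50\Delta_n .
$$

Theorem A4 gives four consequences for classes of finite radius.

- Uniformly consistent estimation is possible exactly when all covering numbers are finite.
- Each rate $n^{-\alpha}$ with $0<\alpha\le1$ is equivalent to a corresponding bound on $H$.
- If $H$ is nonincreasing up to a constant, then $R_{n-1}\asymp\Delta_n/n$ at every $n$.
- Without that condition, $H$ still gives upper and lower bounds on the sample size needed for a given accuracy.

## 5. Examples

### 5.1. Comparable entropy and different risk

Let $d=2^J\ge2$. In the first class, $\theta\in\{0,1\}^d$. An observation reveals $\theta$ with probability $1/d$ and is otherwise blank.

In the second class, the parameter consists of blocks $\theta_j\in\mathbb F_2^{2^j}$, for $0\le j\le J$. With probability $\pi_j=2^j/(2d)$, the observation is $(j,Z,\langle Z,\theta_j\rangle)$, where $Z$ is uniform on $\mathbb F_2^{2^j}$. With the remaining probability it is blank.

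Both classes have $H(r)\asymp dr$ on $[1/d,1]$, and their entropies vanish outside a constant enlargement of this interval. Yet risk $1/d$ requires order $d\log d$ observations in the first class, while $7d$ suffice in the second (Theorem A5). Knowing $H$ up to constants therefore does not determine the risk at each individual sample size, even allowing constant changes in the sample size.

### 5.2. Comparison with Hellinger entropy

The first class has squared Hellinger diameter $2/d$. At $n=d$, the Hellinger analogue of $Y_n$ is thus at most $2$, whereas $C_d\ge dR_{d-1}\ge d(\log2)/e$. Hellinger entropy cannot replace Kullback–Leibler entropy in (2).

The analogue of (3) also fails if both loss and entropy are measured by $h^2$. The squared Hellinger risk of the first class is at most $(2/d)(1-1/d)^k$, so the analogue of $W_n$ is at most $2$. Its $2^d$ members are equidistant, so the analogue of $\Delta_{d^2}$ is at least $d\log2$.

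## 6. Discussion

Under logarithmic loss, covering arguments can be reversed for arbitrary classes: a good code or estimator forces the existence of a small cover. Bounds on risk therefore give bounds on entropy as well as the converse.

The results concern expected loss in a correctly specified model. The estimator requires access to the local covers and need not be computationally efficient. Classes of infinite radius, such as an unrestricted normal location family, may have finite risk after a few observations, and (3) does not describe that risk. We also leave open a corresponding characterisation under misspecification, where the data need not come from the density being approximated.

## Appendix A. Covering theory

### A.1. Standard inequalities

Unmarked integrals are with respect to $\mu$. We also write $D(p\|u)=\int p\log(p/u)$ when $u$ is a subprobability density. We use the variational inequality
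$$
\int pf\le D(p\|q)+\log\int qe^f.\tag{A1}
$$
For probability measures $P,Q$ and an event $G$, Pinsker's inequality and data processing give
$$
P(G)-Q(G)\le\sqrt{D(P\|Q)/2},
\qquad
P(G)\log\frac1{Q(G)}\le D(P\|Q)+\log2.\tag{A2}
$$

Let $\omega_1,\ldots,\omega_L$ be independent with law $\nu$, and let $\epsilon_1,\ldots,\epsilon_L$ be independent uniform signs. For a countable uniformly bounded class $\mathcal F$ and a $K$-Lipschitz function $\phi$, symmetrisation and contraction (Ledoux and Talagrand, 1991; Meir and Zhang, 2003) give
$$
\mathbb E\sup_{\ell\in\mathcal F}
\Big\{\int\phi(\ell)\,d\nu-\frac1L\sum_j\phi(\ell(\omega_j))\Big\}
\le2K\,\mathbb E\sup_{\ell\in\mathcal F}\frac1L\sum_j\epsilon_j\ell(\omega_j).\tag{A3}
$$

The following lemma is classical.

**Lemma A1.** *The estimator (4) satisfies $\mathbb E_pD(p\|\bar Q)\le D(p^m\|Q)/m$. If $Q=\sum_iw_ig_i^m$ is a finite mixture, then $\bar Q$ is a convex combination of the $g_i$, and*
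$$
D(p^m\|Q)\le mD(p\|g_i)+\log(1/w_i)\quad\text{for every }i.
$$

*Proof.* The chain rule gives $D(p^m\|Q)=\sum_i\mathbb E_pD(p\|Q_i)$. Convexity of $D(p\|\cdot)$ proves the first claim. Predictive densities of a mixture are posterior averages; at histories of zero marginal density we use the prior weights. The last claim follows from $Q\ge w_ig_i^m$. ∎

### A.2. Fractional and ordinary covers

Fix $r>0$ and $a\ge0$, and put $b=a+7$. In Lemmas A2 and A3, assume (6) and suppose that some density $p_0$ satisfies
$$
h(p,p_0)\le2\sqrt r\quad(p\in\mathcal B),
\qquad
h(g_\omega,p_0)\le3\sqrt r\quad(\omega\in\Omega).\tag{A4}
$$
Let $q=\int g_\omega\,d\nu(\omega)$. Convexity of $h^2$ gives $h(q,p_0)\le3\sqrt r$. Hence
$$
h^2(p,q)\le25r,\qquad h^2(g_\omega,q)\le36r.\tag{A5}
$$

For almost every $\omega$, the density $g_\omega$ vanishes almost everywhere on $\{q=0\}$. By (6), so does each $p\in\mathcal B$. We may therefore discard null sets and work on $\{0<q<\infty\}$. Define
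$$
m_\omega=\frac{g_\omega+q}{2},
\qquad
u_\omega=\min(m_\omega,e^bq),
\qquad
f_\omega=\log\frac{u_\omega}{q}.
$$

**Lemma A2.** *For every $p\in\mathcal B$:*

*(a) $|f_\omega|\le b$ and $\int qf_\omega^2\le36r$ for every $\omega$;*

*(b) $\nu\{\omega:D(p\|u_\omega)\le40r\}\ge e^{-a}/2$;*

*(c) $D(p\|q)\le(25b+100)r\le40br$.*

*Proof.* We omit the index $\omega$.

(a) Clearly $-\log2\le f\le b$. The function $y\mapsto\log\{(1+y^2)/2\}$ is 1-Lipschitz and vanishes at $1$. Thus
$$
|f|\le|\log(m/q)|\le|\sqrt{g/q}-1|,
$$
and (A5) gives the integral bound.

(b) We have
$$
\int\frac{g^2}{m}=1+\int\frac{(g-q)^2}{2(g+q)}\le1+h^2(g,q).
$$
For $\omega\in G_p$, apply (A1) with reference density $g$ and function $\log(g/m)$. This gives
$$
D(p\|m)\le2D(p\|g)+\log\int\frac{g^2}{m}\le38r.
$$

It remains to bound the cost of truncation. If $m>e^bq$, then $g>4q$ and $m\le g$. Since $\log y\le y$,
$$
T:=\int p\log\frac mu\le e^{-b}\int_{\{g>4q\}}p\,\frac gq.
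$$
We split this integral and use the inequality $y\le4(\sqrt y-\sqrt z)^2$, valid for $y\ge4z\ge0$. The part on $\{p\le4q\}$ is at most
$$
4e^{-b}\int_{\{g>4q\}}g\le16e^{-b}h^2(g,q)\le576e^{-b}r.
$$
Under $\nu(\cdot\mid G_p)$, the mean of $g$ is pointwise at most $e^aq$. The part on $\{p>4q\}$ therefore has conditional mean at most
$$
e^{a-b}\int_{\{p>4q\}}p\le4e^{-7}h^2(p,q)\le100e^{-7}r.
$$
The conditional mean of $T\ge0$ is thus at most $676e^{-7}r<r$. By Markov's inequality, $T\le2r$ with conditional probability at least $1/2$. On that event, $D(p\|u)\le40r$.

(c) Choose $\omega$ with $D(p\|u)\le40r$, and write $s=\sqrt p-\sqrt q$. Jensen's inequality gives $\int qf\le\log\int u\le0$. By (a), (A5) and Cauchy–Schwarz,
$$
\int pf=\int qf+2\int s\sqrt q\,f+\int s^2f\le60r+25br.
$$
Now use $D(p\|q)=D(p\|u)+\int pf$ and $b\ge7$. ∎

**Lemma A3.** *Under the same assumptions, $N(\mathcal B,50r)\le401b^4e^{2a}$.*

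*Proof.* Put
$$
\ell_p(\omega)=D(p\|u_\omega)=D(p\|q)-\int pf_\omega.
$$
These functions are uniformly bounded. They depend continuously, uniformly in $\omega$, on the pair $(p,D(p\|q))$ in the separable space $L^1(\mu)\times\mathbb R$. All suprema below may therefore be taken over a fixed countable subclass.

Fix $\omega_1,\ldots,\omega_L$, and set
$$
F=-\frac1L\sum_j\epsilon_jf_{\omega_j},
\qquad
\lambda=\frac{\sqrt L}{b}.
$$
Use $\cosh x\le e^{x^2/2}$, followed by $e^y\le1+2y$ for $0\le y\le1/2$. Pointwise on $\mathcal X$,
$$
\mathbb E_\epsilon e^{\lambda F}
\le\exp\Big(\frac1{2b^2L}\sum_jf_{\omega_j}^2\Big)
\le1+\frac1{b^2L}\sum_jf_{\omega_j}^2.
$$
By Jensen's inequality and Lemma A2(a), $\mathbb E_\epsilon\log\int qe^{\lambda F}\le36r/b^2$. Inequality (A1) and Lemma A2(c) now give
$$
\mathbb E_\epsilon\sup_{p\in\mathcal B}\int pF
\le\frac b{\sqrt L}\Big(40br+\frac{36r}{b^2}\Big).
$$
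Since $\mathbb E|L^{-1}\sum_j\epsilon_j|\le L^{-1/2}$, it follows that
$$
\mathbb E_\epsilon\sup_{p\in\mathcal B}\frac1L\sum_j\epsilon_j\ell_p(\omega_j)
\le\frac r{\sqrt L}\Big(40b+40b^2+\frac{36}b\Big)
\le\frac{50b^2r}{\sqrt L}.\tag{A6}
$$

Let $\phi$ equal $1$ on $(-\infty,40r]$, equal $0$ on $[50r,\infty)$, and be linear in between. Lemma A2(b) gives $\int\phi(\ell_p)\,d\nu\ge e^{-a}/2$ for every $p$. By (A3) and (A6), some sample $\omega_1,\ldots,\omega_L$ satisfies
$$
\frac1L\sum_j\phi(\ell_p(\omega_j))
\ge\frac{e^{-a}}2-\frac{10b^2}{\sqrt L}
\quad\text{for every }p\in\mathcal B.
$$
Take $L=\lfloor400b^4e^{2a}\rfloor+1$, so that the right side is positive. Every $p$ then has an index $j$ with $D(p\|u_{\omega_j})<50r$. Normalising the $u_{\omega_j}$ to probability densities can only decrease these divergences. ∎

**Theorem A1.** *Suppose that $\mathcal B$ has an $(r,a)$-fractional cover, with $r>0$ and $a\ge0$. Then*
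$$
\log N(\mathcal B,50r)\le4a+14.
$$
*If $a<\log2$, then also $N(\mathcal B,300r)=1$.*

*Proof.* If $h(p,p')>2\sqrt r$, then $G_p$ and $G_{p'}$ are disjoint. Hence a subset of $\mathcal B$ with pairwise distances greater than $2\sqrt r$ has at most $e^a$ members. Choose a maximal such subset. The Hellinger balls of radius $2\sqrt r$ about its members cover $\mathcal B$.

For one of these balls, with centre $p_0$, condition $\nu$ on $\{\omega:h(g_\omega,p_0)\le3\sqrt r\}$. This event contains $G_p$ for every $p\in\mathcal B$ in the ball. Thus (6) remains valid for those $p$, and (A4) holds. Lemma A3 gives
$$
\log N(\mathcal B,50r)\le3a+\log401+4\log(a+7)\le4a+14.
$$
If $a<\log2$, there is only one ball. Lemma A2(c) then proves the second claim, because $25(a+7)+100<300$. ∎

### A.3. Estimators and redundancy

**Lemma A4.** *Let $\rho>0$ and $0\le c<\infty$. Suppose that an estimator $\hat p$ based on $k\ge0$ observations and a law $Q$ on $\mathcal X^k$ satisfy*
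$$
\mathbb E_pD(p\|\hat p)\le\rho,
\qquad
D(p^k\|Q)\le c
\qquad(p\in\mathcal B).
$$
*Then $\log N(\mathcal B,1200\rho)\le150c$.*

*Proof.* Take $\Omega=\mathcal X^k$, $\nu=Q$ and $r=4\rho$. Let $g_\omega$ be the estimate computed from the sample $\omega$. Markov's inequality gives $p^k(G_p)\ge3/4$.

If $c<1/8$, the first inequality in (A2) gives $Q(G_p)\ge3/4-\sqrt{c/2}>1/2$. The second part of Theorem A1 yields $N(\mathcal B,1200\rho)=1$.

If $c\ge1/8$, the second inequality in (A2) gives (6) with $a=\frac43(c+\log2)$. Therefore
$$
\log N(\mathcal B,200\rho)\le\tfrac{16}3c+18\le150c.\qquad\blacksquare
$$

**Theorem A2.** *For every $\mathcal P$ and every $n\ge1$,*
$$
C_n\le\inf_{r>0}\{nr+\log N(\mathcal P,r)\}\le1350\,C_n.
$$

*Proof.* The first inequality follows from Lemma A1 with uniform weights on a cover.

For the second, assume $C_n<\infty$ and fix $c>C_n$. Choose $Q$ with $\sup_pD(p^n\|Q)\le c$. By Lemma A1, the estimator $\bar Q$ has risk at most $c/n$. Lemma A4 gives $\log N(\mathcal P,1200c/n)\le150c$. Thus $Y_n\le1350c$, and we let $c$ decrease to $C_n$. ∎

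## Appendix B. Minimax risk

### B.1. Lower and upper bounds

**Lemma A5.** *If $k\ge0$ and $R_k<r/20000$, then $H(r)\le150kr$.*

*Proof.* For each $q$, apply Lemma A4 to $B(q,r)$ with $Q=q^k$, $c=kr$ and $\rho=r/20000$. The resulting radius $1200\rho$ is less than $r/16$. ∎

Assume from now on that $R_0<\infty$. Call an estimator *simple* if it takes finitely many values and each value $q$ satisfies $\sup_{p\in\mathcal P}D(p\|q)<\infty$. Let $\tilde R_k$ be the minimax risk over simple estimators. This sequence is nonincreasing, with $R_k\le\tilde R_k$ and $\tilde R_0=R_0$. Using simple estimators avoids any measurable selection of covers.

**Lemma A6.** *Let $m\ge1$ be an integer and let $\rho\ge6/m$. Suppose that $H(r)\le mr/16$ for every $r\ge\rho$. Then, for every $k\ge0$,*
$$
\tilde R_{k+m-1}\le\tfrac38\tilde R_k+\tfrac14\rho.
$$

*Proof.* Apply a simple estimator to the first $k$ observations, and condition on its value $q$. Choose an integer $J\ge0$ with $B(q,2^J\rho)=\mathcal P$. For $0\le j\le J$, choose a cover $\mathcal G_j$ of $B(q,2^j\rho)$ at radius $2^j\rho/16$ such that
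$$
\log|\mathcal G_j|\le m2^j\rho/16.
$$
Give each member of $\mathcal G_j$ weight $2^{-j-1}/|\mathcal G_j|$, and give the remaining mass to $q$. Let $\hat p$ be the progressive mixture computed from the next $m-1$ observations.

Fix $p\in\mathcal P$, write $\delta=D(p\|q)$, and let $j\ge0$ be least with $2^j\rho\ge\delta$. Then $2^j\rho\le\rho+2\delta$. If $j\ge1$, the inequality $\log y\le y/e$ gives
$$
j\log2\le\frac{2\delta}{e\rho}\le\frac{m\delta}{8}.
$$
This bound also holds when $j=0$. By Lemma A1,
$$
\mathbb E_p\{D(p\|\hat p)\mid q\}
\le\frac{2^j\rho}{8}+\frac{(j+1)\log2}{m}
\le\frac38\delta+\Big(\frac18+\frac{\log2}{6}\Big)\rho
\le\frac38\delta+\frac14\rho.
$$

To make $\hat p$ simple, write it as a combination of the $S$ candidates with weights $w_i$. For a positive integer $L$, replace these by weights proportional to $\lfloor Lw_i\rfloor+1$. The new weights take finitely many values, are strictly positive, and are at least $w_iL/(L+S)$. The loss increases by at most $\log(1+S/L)$. Each resulting density dominates a positive multiple of $q$, so the new estimator is simple.

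Average over the finitely many values of $q$, let $L\to\infty$, and take the infimum over the preliminary estimator. ∎

**Theorem A3.** *If $R_0<\infty$, then for every $n\ge1$,*
$$
\frac{\Delta_n}{3\times10^6}\le W_n\le50\Delta_n.
$$

*Proof.* For the lower bound, fix $r>0$. If $nr\le20000W_n$, then $\min\{nr,H(r)\}\le20000W_n$. Otherwise put $k=\lfloor20000W_n/r\rfloor\le n-1$. Then
$$
R_k\le\frac{W_n}{k+1}<\frac r{20000}.
$$
Lemma A5 gives $H(r)\le150kr\le3\times10^6W_n$. This proves the lower bound and shows that $\Delta_n$ is finite.

For the upper bound, fix $1\le m\le n$ and put $\rho=(16\Delta_n+6)/m$. If $r\ge\rho$, then $nr>\Delta_n$. The definition of $\Delta_n$ therefore gives $H(r)\le\Delta_n\le mr/16$, so Lemma A6 applies.

Write $v_k=k\tilde R_{k-1}$. For $1\le k\le n$ and $m=\lceil k/2\rceil$,
$$
v_k\le2m\tilde R_{2m-2}\le\tfrac34v_m+8\Delta_n+3.
$$
All the $v_k$ are finite. Taking the maximum over $k$ and rearranging gives
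$$
W_n\le32\Delta_n+12.\tag{A7}
$$

It remains to remove the additive constant. The case $R_0=0$ is trivial, so suppose $R_0>0$. One ball of radius $2R_0$ contains $\mathcal P$, but no ball of radius $R_0/8$ does. Hence $H(2R_0)\ge\log2$ and
$$
\Delta_n\ge\min\{2nR_0,\log2\}.
$$
If $2nR_0\le\log2$, then $W_n\le nR_0\le\Delta_n$. Otherwise $12\le18\Delta_n$, and (A7) completes the proof. ∎

### B.2. Rates and sample sizes

**Theorem A4.** *Suppose that $R_0<\infty$.*

*(a) $R_n\to0$ if and only if $N(\mathcal P,r)<\infty$ for every $r>0$.*

*(b) For $0<\alpha\le1$, we have $R_n=O(n^{-\alpha})$ if and only if $\sup_{r>0}r^{1/\alpha-1}H(r)<\infty$.*

*(c) Suppose that $A\ge1$ and $H(s)\le AH(r)$ whenever $0<r\le s$. Then, for every $n\ge1$,*
$$
\frac{\Delta_n}{6\times10^6An}\le R_{n-1}\le\frac{50\Delta_n}{n}.
$$

*(d) Let $n(\varepsilon)=\inf\{k:R_k\le\varepsilon\}$ and $\Gamma(\varepsilon)=\sup_{r\ge\varepsilon}H(r)/r$. For $0<\varepsilon\le R_0$,*
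$$
\frac{\Gamma(20001\varepsilon)}{150}
\le n(\varepsilon)
\le\Big(16\Gamma(\varepsilon)+\frac6\varepsilon\Big)
\Big\lceil\log_2\frac{2R_0}{\varepsilon}\Big\rceil .
$$

*Proof.* (a) Sufficiency follows from (1). For necessity, choose $k$ with $R_k<r/1200$ and choose $q$ with $\sup_pD(p\|q)<\infty$. Apply Lemma A4 with $Q=q^k$.

(b) Suppose $R_k\le K(k+1)^{-\alpha}$ for every $k\ge0$. Lemma A5 with $k=\lfloor(20000K/r)^{1/\alpha}\rfloor$ gives
$$
H(r)\le150(20000K)^{1/\alpha}r^{1-1/\alpha}.
$$
Conversely, if $H(r)\le Kr^{1-1/\alpha}$ for every $r$, then
$$
\min\{nr,H(r)\}\le(nr)^{1-\alpha}H(r)^\alpha\le K^\alpha n^{1-\alpha}.
$$
Now apply Theorem A3.

(c) The upper bound follows from Theorem A3. For the lower bound, assume $\Delta_n>0$ and choose $s$ with $\min\{ns,H(s)\}>\Delta_n/2$. Put $r=\Delta_n/(300An)$, which is at most $s$. Then
$$
H(r)\ge H(s)/A>150nr.
$$
Lemma A5 gives $R_{n-1}\ge R_n\ge r/20000$.

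(d) The lower bound follows from Lemma A5. For the upper bound, assume $\Gamma(\varepsilon)<\infty$. Apply Lemma A6 repeatedly with $\rho=\varepsilon$ and $m=\lceil16\Gamma(\varepsilon)+6/\varepsilon\rceil$. After $t$ steps,
$$
\tilde R_{t(m-1)}\le(3/8)^tR_0+2\varepsilon/5.
$$
This is at most $\varepsilon$ when $t=\lceil\log_2(2R_0/\varepsilon)\rceil$. ∎

## Appendix C. Calculations for the examples

**Theorem A5.** *Both classes in Section 5.1 satisfy*
$$
H(r)\le12dr\quad(r>0),
\qquad
H(r)\ge dr/4\quad(1/d\le r\le1).
$$
*Both have $H(r)=0$ for $r<1/(8d)$ and for $r\ge12$. The first class has $R_k\ge(1-1/d)^k\log2$ for every $k$. The second has $R_{7d}<1/d$.*

*Proof.* Consider the first class. Suppose $B(q,r)$ is nonempty, and let $\tilde q$ be $q$ conditioned on a nonblank observation. The chain rule gives
$$
D(p_\theta\|q)\ge d^{-1}\log\{1/\tilde q(\theta)\}.
$$
Thus $|B(q,r)|\le e^{dr}$. This proves the upper bound on $H$ and its vanishing at small radii.

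Any $2^l$ members lie within divergence $l(\log2)/d$ of their average. Taking $l=d$ shows that the whole class lies in a ball of radius $\log2$, so $H(r)=0$ for $r\ge12$. For $1/d\le r\le1$, take $l=\lfloor dr\rfloor\ge dr/2$. Then
$$
H(r)\ge l\log2-dr/16\ge dr/4.
$$

Under the uniform prior, an entirely blank sample leaves the posterior uniform. The conditional Bayes risk is then $\log2$. This event has probability $(1-1/d)^k$, which proves the risk bound.

Now consider the second class. Replacing every parity bit by a fair coin gives a density within divergence $\sum_j\pi_j\log2\le\log2$ of every member. Hence $H(r)=0$ for $r\ge12$.

If two parameters differ in block $j$, their parity bits disagree for half the values of $Z$. Their squared Hellinger distance is therefore at least $\pi_j$. A divergence ball of radius $r$ has squared Hellinger diameter at most $4r$, so its members agree in every block with $2^j>8dr$. It contains at most $2^{16dr}$ members, and at most one when $r<1/(8d)$.

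For $1/d\le r\le1$, choose $j$ with $dr/2<2^j\le dr$, and let only block $j$ vary. These $2^{2^j}$ densities lie in a ball of radius $\pi_j\log2\le r$. Since $\pi_j>r/4$, no ball of radius $r/16$ contains two of them. Hence $H(r)\ge2^j\log2\ge dr/4$.

Finally, estimate a block exactly when its observed vectors $Z$ span $\mathbb F_2^{2^j}$. Otherwise predict its parity bit by a fair coin. A union bound over nonzero vectors orthogonal to all the observed $Z$ bounds the failure probability by
$$
2^{2^j}(1-\pi_j/2)^k\le\exp\{2^j(\log2-k/(4d))\}.
$$
At $k=7d$, this is at most $e^{-2^j}$. Therefore
$$
R_{7d}\le\frac{\log2}{2d}\sum_{j\ge0}2^je^{-2^j}<\frac1d.\qquad\blacksquare
$$
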